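\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{conj}[thm]{Conjecture}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Mt}{\widetilde{M}}
\newcommand{\CCt}{\widetilde{CC}}
\newcommand{\Mbar}{\overline{\mathcal{M}}}
\newcommand{\contr}{\mathrm{contr}}

\title[Universal tightness and contact homology]{Universally tight contact 3--manifolds have nontrivial contact homology}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the contact homology of a closed universally tight contact $3$--manifold is never zero. If the manifold is aspherical, the contact homology of the contractible Reeb orbits is $\Q$, as it is for a hypertight contact structure. It follows that universal tightness is equivalent to the nonvanishing of contact homology in all finite covers, and that there is no exact symplectic cobordism from a universally tight contact manifold to an overtwisted one.
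\end{abstract}

\maketitle

\section{Introduction}

Two Floer theoretic invariants are commonly used to show that a contact structure $\xi$ on a closed $3$--manifold $M$ is tight. One is the Ozsv\'ath--Szab\'o class $c(\xi)$ \cite{OS}. The other is the contact homology algebra $CH(M,\xi)$ of Eliashberg, Givental and Hofer \cite{EGH}, whose construction was completed by Pardon \cite{P} and by Bao and Honda \cite{BH}. Both vanish when $\xi$ is overtwisted \cite{OS,Y,BvK}, and neither vanishes when $\xi$ is Stein fillable.

One would like a converse, at least for universally tight contact structures. For the Ozsv\'ath--Szab\'o class there is none. Ghiggini \cite{G} found universally tight contact structures whose class vanishes even with twisted coefficients, and further vanishing examples are due to Massot \cite{Ma} and to Baldwin and Etnyre \cite{BE}. For contact homology the problem is discussed by Bourgeois and Niederkr\"uger \cite{BN}. Avdek \cite{A} showed that contact homology can vanish for a tight contact structure, and more examples appear in \cite{LZ,ALZ}. In the positive direction, nonvanishing has been deduced either from a symplectic filling or from a contact form whose contractible Reeb orbits are under control. The simplest case is that of a \emph{hypertight} form, which has no contractible orbit. Such forms were built by Colin and Honda on toroidal manifolds \cite{CH} and by Zung near taut foliations \cite{Z}, and the examples of \cite{G} are hypertight too. These results do not decide whether universal tightness alone prevents contact homology from vanishing. We show that it does.

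\begin{thm}\label{main}
Let $(M,\xi)$ be a closed universally tight contact $3$--manifold. Then there is a unital algebra homomorphism $CH(M,\xi)\to\Q$. In particular $CH(M,\xi)\neq 0$.
\end{thm}

The essential case is that of an aspherical manifold, where we prove more. Denote by $CH^{\contr}(M,\xi)$ the version of contact homology which uses only the contractible orbits.

\begin{thm}\label{aspherical}
If $(M,\xi)$ is a closed, aspherical, universally tight contact $3$--manifold, then $CH^{\contr}(M,\xi)\cong\Q$.
\end{thm}

Fundamental groups of $3$--manifolds are residually finite, so an overtwisted disc in the universal cover embeds in a finite cover. Theorem \ref{main} therefore characterises universal tightness.

\begin{cor}\label{character}
A contact structure on a closed $3$--manifold is universally tight if and only if its pull-back to every finite cover has nontrivial contact homology.
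\end{cor}

In particular all the closed $3$--dimensional examples of \cite{A,LZ,ALZ} with vanishing contact homology are virtually overtwisted. An exact cobordism induces a unital map from the contact homology of its convex end to that of its concave end, so we also obtain the following.

\begin{cor}\label{cobordism}
If the concave end of an exact symplectic cobordism of dimension four is universally tight, then its convex end has nontrivial contact homology, and is therefore tight.
\end{cor}

For a hypertight concave end, the tightness of the convex end goes back to Hofer's work \cite{Ho}; see \cite[Section 7]{G}.

To prove Theorem \ref{aspherical} we lift the contact homology complex to the universal cover, which is the standard $\R^3$. A cycle of the lifted complex involves finitely many orbits, and these lie deep inside a Darboux ball. Sections \ref{construction} and \ref{confinement} provide a cobordism which shows that such a cycle is homologous to a constant. The null-homologies obtained in this way are not equivariant. However, the deck group permutes the orbits freely, and an algebraic argument in Section \ref{computation} then brings the conclusion down to $M$.

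\begin{rem}
We use Pardon's definition of contact homology, with rational coefficients. Apart from Proposition \ref{base}, which compares a manifold with a finite cover, we need only the statement of his main theorem. The proof of that proposition applies his construction to a smaller collection of charts.
\end{rem}

\section{Construction of the cobordism}\label{construction}

Contact structures are positive and cooriented, and manifolds are connected unless they are written as disjoint unions. If $\alpha$ is a contact form on $N$, we denote its Reeb vector field by $R$ and call the period of a closed orbit its \emph{action}. The symplectisation is $(\R\times N,e^s\alpha)$. A complex structure $J$ on $\ker\alpha$ compatible with $d\alpha$ is extended to $\R\times N$ by $J\partial_s=R$. A \emph{Darboux ball} is the image of a closed round ball centred at the origin of $(\R^3,\ker(dz+x\,dy-y\,dx))$ under a contact embedding of a neighbourhood of that ball.

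The next lemma is a form of the creation of a cancelling pair of Weinstein handles.

\begin{lemma}\label{ball}
Let $\alpha$ be a nondegenerate contact form on a closed $3$--manifold $N$, and let $B\subset N$ be a Darboux ball. There are a function $h$ with compact support in $(-\infty,0)\times N$ and a closed $4$--ball $D\subset(-\infty,1)\times N$ such that, for $\lambda=e^s\alpha+dh$,
\begin{enumerate}
\item $(D,\lambda)$ is isomorphic to a star-shaped domain in $\C^2$ with its radial Liouville form, and the contact form $\alpha_S$ induced on $S=\partial D$ is nondegenerate;
\item $\{0\}\times B\subset S$, and $D$ is disjoint from $(0,\infty)\times B$.
\end{enumerate}
\end{lemma}

\begin{proof}
Take symplectic coordinates around a point $o\in\R\times N$. The radial Liouville form differs from $e^s\alpha$ by an exact form, so there is a compactly supported $h$ for which $\lambda=e^s\alpha+dh$ is radial near $o$. The Liouville vector field of $\lambda$ equals $\partial_s$ outside a compact set, hence it is complete. Let $\mathcal U$ be the set of points which tend to $o$ under the backward flow. The flow identifies $(\mathcal U,\lambda)$ with $\C^2$.

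Suppose that $h$ is supported in $(s_0,s_1)\times N$. Then $\mathcal U\subset\{s>s_0\}$. Since $\mathcal U$ has infinite volume and $[s_0,s_1]\times N$ has finite volume, $\mathcal U$ meets $\{s>s_1\}$. Thus $\mathcal U\supset[s_1,\infty)\times V$ for a nonempty open set $V\subset N$.

The contact flow $(e^{-t}x,e^{-t}y,e^{-2t}z)$, cut off outside $B$, shrinks $B$ into any neighbourhood of its centre. Moreover contactomorphisms act transitively on $N$. Hence there is a contactomorphism $\phi$ of $N$ with $\phi(B)\subset V$. It lifts to a diffeomorphism of $\R\times N$ which preserves $e^s\alpha$ and commutes with the translations. We pull $\lambda$ back by this lift and by a large translation, and rescale it. After this we may assume that $h$ is supported in $\{s<-1\}$, and that $\mathcal U\supset[-1,\infty)\times V$ where $V$ is now a neighbourhood of $B$.

The hypersurface $\{0\}\times V$ is transverse to the rays of $\mathcal U\cong\C^2$ and meets each of them at most once. So it is a radial graph over an open subset of the unit sphere. It lies in $\mathcal U\cap\{s<1\}$, which is open and star-shaped. Using a partition of unity we extend $\{0\}\times B$ to a radial graph $S\subset\mathcal U\cap\{s<1\}$ over the whole sphere. The domain $D$ bounded by $S$ satisfies (2), since the points of $(0,\infty)\times B$ lie beyond $S$ on their rays.

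Finally, the closed orbits of $\alpha_S$ contained in $\{0\}\times B$ are orbits of $\alpha$, and are nondegenerate. Every other closed orbit meets the open set $S\setminus(\{0\}\times B)$. A generic small perturbation of $S$ relative to $\{0\}\times B$ therefore makes $\alpha_S$ nondegenerate.
\end{proof}

\begin{dfn}\label{W}
With the notation of Lemma \ref{ball}, we set
\[
W=\big((\R\times N)\setminus\operatorname{int}D\big)\cup_S\big((-\infty,0]\times S\big),
\]
with Liouville form $\lambda$ on the first piece and $e^s\alpha_S$ on the second. We also set $W'=(\R\times N)\sqcup\C^2$, where $\C^2$ is regarded as the completion of $D$.
\end{dfn}

The exact cobordism $W$ has positive end $N$ and negative end $N\sqcup S$, while $W'$ has positive end $N\sqcup S$ and negative end $N$. Gluing $W'$ under $W$ gives back $(\R\times N,\lambda)$, and the forms $e^s\alpha+t\,dh$, $t\in[0,1]$, deform this cobordism to the symplectisation.

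By Lemma \ref{ball}(2), the half cylinders $[0,\infty)\times B\subset\R\times N$ and $(-\infty,0]\times B\subset(-\infty,0]\times S$ form a properly embedded copy of $\R\times B$ in $W$. The Liouville form on it is $e^s\alpha$. Given $J$ on $N$, we extend $J|_B$ to a compatible complex structure on $\ker\alpha_S$. We then fix a compatible almost complex structure on $W$ which equals $J$ on $\R\times B$ and is the given cylindrical one on the three ends
\[
[1,\infty)\times N,\qquad(-\infty,a]\times N,\qquad(-\infty,0]\times S .
\]
Here $a<0$ is any level lying below $D$ and below the support of $h$.

\section{Confinement of the holomorphic curves}\label{confinement}

In this section $M$ is a closed $3$--manifold with a nondegenerate contact form $\alpha$ and a compatible $J$. We use the same letters for their pull-backs to the covers of $M$. We give the universal cover $\Mt$ the metric $\alpha^2+d\alpha(\cdot,J\cdot)$, and $\R\times\Mt$ the product metric. The open ball of radius $r$ around $x\in\Mt$ is denoted by $U(x,r)$. The area form of a holomorphic curve is the pull-back of $ds\wedge\alpha+d\alpha$, and both summands are nonnegative on it. Holomorphic maps are assumed to be nonconstant on each component of their domain.

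The proof of the next lemma is modelled on Taubes's use of currents in compactness arguments \cite{T}.

\begin{lemma}\label{local}
For every $E>0$ there is $\rho=\rho(E)$ with the following property. Let $x\in\Mt$, and let $u\colon\Sigma\to\R\times U(x,\rho)$ be a proper holomorphic map from a Riemann surface without boundary. Suppose that $\int_\Sigma u^*d\alpha\le E$ and that
\begin{equation}\label{slab}
\operatorname{area}\big(u^{-1}\{t\le s\le t+1\}\big)\le E\quad\text{for all }t\in\R .
\end{equation}
Then no path in $\Sigma$ projects to a path from $U(x,1)$ to $\Mt\setminus U(x,\rho-1)$.
\end{lemma}

\begin{proof}
By the monotonicity lemma \cite{Si} there is $c>0$ such that, for all sufficiently small $r$, a proper holomorphic curve through the centre of a ball of radius $r$ in $\R\times\Mt$ has area at least $cr^2$ in that ball. Put $T=33E/c$. The closed orbits in $\Mt$ of action at most $T$ cover finitely many orbits in $M$. Their union therefore has an open neighbourhood $\mathcal N$, invariant under the deck group, whose components have diameter at most $T+1$.

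We claim that there is $\hbar>0$ with the following property. If $y\notin\mathcal N$, and $v$ is a proper holomorphic map to $\R\times U(y,T+2)$ which satisfies \eqref{slab} and meets $\R\times\{y\}$, then $\int v^*d\alpha\ge\hbar$.

Suppose not, and take such maps $v_k$ with $\int v_k^*d\alpha\to0$. After translations and deck transformations we may assume that $v_k$ passes through $(0,y_k)$, with $y_k\to y\notin\mathcal N$. By \eqref{slab}, a subsequence of the area measures $\mu_k$ of the $v_k$ converges weakly on $\R\times U(y,T+1)$ to a measure $\mu$. Every open slab of width one has measure at most $E$. For small $r$, the closed ball $b_r$ of radius $r$ around $(0,y)$ has measure at least $cr^2$.

Let $f$ be a smooth function with compact support in $\R\times U(y,T+1)$. If $\zeta$ is a unit tangent vector with component $w$ in the contact plane, then
\[
d\alpha(\zeta,J\zeta)=|w|^2,\quad
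d(f\,ds)(\zeta,J\zeta)=-Rf+O(|w|),\quad
d(f\alpha)(\zeta,J\zeta)=\partial_sf+O(|w|).
\]
By Stokes' theorem $d(f\,ds)$ and $d(f\alpha)$ integrate to zero over $v_k$. By the Cauchy--Schwarz inequality the integral of $|w|$ over the part of $v_k$ lying in the support of $f$ tends to zero. Hence $\int Rf\,d\mu=\int\partial_sf\,d\mu=0$, which means that $\mu$ is invariant under the local flows of $R$ and $\partial_s$.

Since $y\notin\mathcal N$, the Reeb trajectory of length $T$ starting at $y$ is embedded, and so it has a flow box. Move $b_r$ along $\partial_s$ for a time in $4r\Z\cap[0,\frac12]$ and along $R$ for a time in $4r\Z\cap[0,T]$. For small $r$ we obtain at least $T/(32r^2)$ disjoint sets. They lie in an open slab of width one, and each has measure at least $cr^2$. Thus $cT/32\le E$, which contradicts the choice of $T$. This proves the claim.

Now put $\Delta=3T+6$, choose an integer $m>E/\hbar$, and let $\rho=(m+1)\Delta$. Suppose that there is a path as in the statement. For $j=1,\dots,m$ its projection has a subpath along which the distance from $x$ runs through $[j\Delta,j\Delta+T+2]$. This subpath is too large to lie in a component of $\mathcal N$, so it contains a point $y_j\notin\mathcal N$. The balls $U(y_j,T+2)$ are disjoint and contained in $U(x,\rho)$. By the claim $\int u^*d\alpha\ge m\hbar>E$, a contradiction.
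\end{proof}

The radius in the next statement does not depend on the cover or on the cobordism.

\begin{prop}\label{confined}
Let $\gamma$ be a closed orbit in $\Mt$ of action at most $L$, and let $x$ be a point of $\gamma$. Let $N$ be a finite cover of $M$, and let $B\subset\Mt$ be a Darboux ball which contains $U(x,\rho(14L))$ and projects injectively to $N$. Construct $W$ from $N$ and the image of $B$. Then every connected finite energy holomorphic curve in $W$, whose only positive end is at the image of $\gamma$, is contained in $\R\times B$. In particular all its negative ends are at orbits in $S$.
\end{prop}

\begin{proof}
Let $u$ be such a curve. By Stokes' theorem, the integral of $\alpha$ over a level $u^{-1}(\{t\}\times N)$ with $t\ge1$ lies between $0$ and $L$. Hence in the positive end the integral of $d\alpha$, and the integral of $ds\wedge\alpha$ over any slab of width one, are at most $L$.

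Apply Stokes' theorem to the compact part of $W$ bounded by the three ends. The integral of $d\lambda$ over this part and the integrals of $\lambda$ over its two negative boundary components are nonnegative, and their sum is at most $eL$. So in the end $(-\infty,0]\times S$ the previous two estimates hold with $eL$ in place of $L$. On $[0,1]\times B$ the form $d\lambda$ dominates $ds\wedge\alpha+d\alpha$ on complex lines, so the area of $u$ there is at most $eL$.

We have $(1+2e)L<7L$. Therefore the restriction of $u$ to the preimage of $\R\times U(x,\rho(14L))$, which is proper, satisfies the hypotheses of Lemma \ref{local} with $E=14L$. Near its positive puncture $u$ has points which project to $U(x,1)$. Its domain is connected, so by Lemma \ref{local} it never leaves $\R\times U(x,\rho(14L)-1)$.
\end{proof}

\section{Contact homology}\label{review}

We first collect the facts about contact homology that we need, following \cite[Section 1]{P}. Then we lift them to covering spaces.

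A \emph{type} $\tau=(\gamma^+,\Gamma^-,\beta)$ consists of a closed orbit $\gamma^+$, a finite family of closed orbits $\Gamma^-$, and a homotopy class $\beta$ of maps of a connected genus zero surface with positive end $\gamma^+$ and negative ends $\Gamma^-$. We denote by $\Mbar(\tau)$ the moduli space of holomorphic buildings of type $\tau$, with asymptotic markers. It is compact, and for a given $\gamma^+$ it is nonempty for only finitely many types \cite{BEHWZ}. For families of cobordisms one also allows finite disjoint unions of types.

\begin{thm}[Pardon {\cite[Theorem 1.1]{P}}]\label{pardon}
Consider one of the following:
\begin{itemize}
\item the symplectisation of a closed manifold with a nondegenerate contact form and a compatible $J$;
\item an exact cobordism between such manifolds, with a tame almost complex structure which is cylindrical on the ends;
\item a one-parameter family of such cobordisms with fixed ends;
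\item a one-parameter family which breaks into two such cobordisms.
\end{itemize}
The manifolds may be disconnected. In each case there is a nonempty set of auxiliary data. Data given on the ends of a cobordism, or compatible data given on the extremities of a family, can always be extended. Each datum assigns a rational virtual count to every type of virtual dimension zero. The counts are invariant under isomorphisms of types and have the following properties.
\begin{enumerate}
\item If $\Mbar(\tau)$ is regular and contains no broken curve, its virtual count is its signed count. In particular the count of an empty moduli space is zero.
\item If $\tau$ has virtual dimension one, the sum of the counts of the codimension one strata of $\Mbar(\tau)$ is zero. The count of a stratum is the product of the counts of its pieces, divided by the order of its automorphism group over $\tau$.
\end{enumerate}
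\end{thm}

Let $CC(Y)$ be the free $\Z/2$--graded commutative unital $\Q$--algebra on the good closed orbits of $Y$. We fix an orientation of the determinant line of each good orbit. The following statements are formal consequences of Theorem \ref{pardon}.
\begin{enumerate}
\item[(a)] The counts in the symplectisation define a differential $d$ on $CC(Y)$.
\item[(b)] The counts in a cobordism $X$ from the positive end $Y^+$ to the negative end $Y^-$ define a unital map of differential algebras $\Phi_X\colon CC(Y^+)\to CC(Y^-)$.
\item[(c)] A deformation of $X$ changes $\Phi_X$ by a chain homotopy. The map of a glued cobordism is chain homotopic to the composition of the maps of its two parts.
\end{enumerate}
The homology of $CC(Y)$ is the contact homology $CH(Y,\xi)$. For a disjoint union it is the tensor product of the contact homologies of the components.

A genus zero curve with a noncontractible positive end has a noncontractible negative end. So the noncontractible orbits generate a differential ideal. The quotient by this ideal is $CC^{\contr}(Y)$, and its homology $CH^{\contr}(Y,\xi)$ is again an invariant of $\xi$.

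Now let $\pi$ be a torsion free group. Suppose that all the manifolds and cobordisms under consideration are given compatible principal $\pi$--coverings with simply connected components. The stabiliser of a compact set upstairs is finite, hence trivial. It follows that the closed orbits upstairs are the lifts of the contractible orbits, that they have the same multiplicities as their images, and that $\pi$ permutes them freely. Let $\CCt(Y)$ be the free graded commutative algebra on the good closed orbits in the covering of $Y$.

\begin{lemma}\label{lift}
Statements (a), (b) and (c) hold for the algebras $\CCt$. The coefficient of a type upstairs vanishes if its moduli space is empty. The group $\pi$ acts on $\CCt(Y)$ by automorphisms of differential algebras, and the quotient by the ideal generated by the elements $\gamma-g\gamma$ is $CC^{\contr}(Y)$.
\end{lemma}

\begin{proof}
The fundamental group of a genus zero surface is normally generated by its boundary curves. Hence a map of such a surface with contractible ends lifts to the covering, and the lift is determined by that of the positive end. Homotopies lift in the same way. So the types upstairs with a given positive end $\gamma$ correspond bijectively to the types downstairs whose positive end is the image of $\gamma$ and whose negative ends are contractible. The correspondence identifies the groups of automorphisms fixing the positive end.

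In a building of such a type every intermediate orbit is capped off by the part of the building below it, so it also has closed lifts. Therefore the correspondence identifies the moduli spaces together with their strata. For disjoint unions of types we argue one component at a time.

We define the virtual count of a type upstairs to be that of its image. These numbers are $\pi$--invariant, and they satisfy (1) and (2) of Theorem \ref{pardon}, because the equation for a type upstairs is term by term the equation for its image. This gives (a), (b) and (c). The bijection between types also shows that the projection $\CCt(Y)\to CC^{\contr}(Y)$ commutes with the differentials.
\end{proof}

For the rest of this section $M$ is closed and aspherical, so that $\pi_1(M)$ is torsion free, and the covering is $\Mt$. We say that a closed orbit $\delta$ in $\Mt$ is a \emph{descendant} of $\gamma$ if $\delta=\gamma$, or if $\delta$ is a negative end of a genus zero building in $\R\times\Mt$ whose only positive end is $\gamma$. Here bad orbits are allowed. The relation is transitive, and by compactness every orbit has finitely many descendants. A descendant of $\gamma$ other than $\gamma$ has smaller action, since the only curve with one negative end and zero $d\alpha$--energy is the trivial cylinder. The element $d\gamma$ is a polynomial in these proper descendants.

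\begin{lemma}\label{trivial}
For any auxiliary data, the map induced on $\CCt(M)$ by the symplectisation, regarded as a cobordism, sends each generator $\gamma$ to a nonzero multiple of $\gamma$ plus a polynomial in the proper descendants of $\gamma$. In particular it is an isomorphism.
\end{lemma}

\begin{proof}
The only buildings with positive end $\gamma$ which have $\gamma$ among their negative ends are the trivial cylinders. They are regular, and since $\gamma$ is good all choices of markers contribute with the same sign. So the first statement follows from Theorem \ref{pardon}(1). The second follows by induction on the action.
\end{proof}

If $q\colon N\to M$ is a finite covering, then $\CCt(M)$ and $\CCt(N)$ have the same generators. Their differentials are defined by different auxiliary data, and we need to compare them.

\begin{prop}\label{base}
Give $N$ the pull-backs of $\alpha$ and $J$. For any auxiliary data $\theta$ on $M$ and $\theta'$ on $N$ there is an isomorphism of unital differential algebras $\Xi\colon\CCt(M)\to\CCt(N)$ which sends each generator to a polynomial in its descendants.
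\end{prop}

\begin{proof}
We recall how Theorem \ref{pardon} is proved. The strata of the moduli spaces are indexed by decorated trees $T$. In \cite[Section 3]{P} each space $\Mbar(T)$ is given an implicit atlas. Its charts are indexed by the finite collections of \emph{thickening data} attached to $T$ and to its subtrees. A thickening datum consists of a codimension two submanifold of the target, which is used to put marked points on the domain, and a finite dimensional space of perturbations of the Cauchy--Riemann equation. The chart is the space of solutions of the perturbed equation. These atlases are compatible with the passage to a stratum and with the concatenation of trees.

In \cite[Section 4]{P} the auxiliary data are defined as diagrams of chain complexes, indexed by the trees and built from these atlases. Their existence and the extension property are proved by induction on $T$. The inductive step involves only the strata of $T$ and their subtrees, and it uses only the axioms of an implicit atlas and the compatibilities just mentioned. So the construction can be restricted to a class of trees which is closed under strata, subtrees and concatenation. It can also be carried out with any subcollection of the thickening data which is invariant under morphisms of trees, provided that the charts still cover the moduli spaces. Indeed the other axioms, and the compatibilities, are inherited by subatlases.

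We apply this to the cobordism $\R\times N$, keeping only the trees all of whose orbits are contractible. For the trees which lie in the positive end we allow only the pull-backs by $q$ of the thickening data on $\R\times M$. For all other trees we allow all thickening data.

Let $T$ be a tree in the positive end. By the unique lifting used in Lemma \ref{lift}, composition with $q$ is a homeomorphism $\Mbar(T)\to\Mbar(qT)$. The same holds for the spaces of solutions of the perturbed equations, because the submanifolds and the perturbations are pulled back. The linearised operators correspond, hence so do the regular loci and the orientations. Thus the restricted atlas of $\Mbar(T)$ is isomorphic to the full atlas of $\Mbar(qT)$, and in particular its charts cover. For a tree with one vertex which is not in the positive end, no chart has been removed. The moduli space of an arbitrary tree is covered by the products of the charts of its vertices. So the restricted construction applies.

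The functor $T\mapsto qT$ commutes with concatenation, and it identifies the strata of $T$ with those of $qT$, together with their atlases. Hence the diagram $\theta$ pulls back to an auxiliary datum for the positive end, and the resulting count for $T$ is the count given by $\theta$ for $qT$. We extend this datum and $\theta'$ over the cobordism, and lift all the counts to $\Mt$ as in Lemma \ref{lift}. At the positive end we recover the differential of $\CCt(M)$, and at the negative end that of $\CCt(N)$. The counts in the cobordism define $\Xi$, and the proof of Lemma \ref{trivial} applies to it.
\end{proof}

\section{Computation of the contact homology}\label{computation}

In this section $(M,\xi)$ is closed, aspherical and universally tight. We fix a nondegenerate contact form $\alpha$, a compatible $J$ and an auxiliary datum. By geometrisation $\Mt$ is diffeomorphic to $\R^3$, and $\pi=\pi_1(M)$ is residually finite; see \cite{He,AFW}. By Eliashberg's theorem \cite{E2} every tight contact structure on $\R^3$ is standard. Therefore every compact subset of $\Mt$ lies in a Darboux ball.

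\begin{prop}\label{upstairs}
The unit $\Q\to\CCt(M)$ induces an isomorphism in homology.
\end{prop}

\begin{proof}
Let $F$ be a finite set of closed orbits in $\Mt$ which contains all the descendants of its elements. Every element of $\CCt(M)$ is a polynomial in the good orbits of some such set. Let $L$ be the largest action of an orbit in $F$. Choose a Darboux ball $B\subset\Mt$ which contains the $\rho(14L)$--neighbourhood of every orbit of $F$. Only finitely many $g\in\pi$ satisfy $gB\cap B\neq\emptyset$. By residual finiteness there is a finite cover $N$ of $M$ to which $B$ projects injectively.

Let $W$ and $W'$ be the cobordisms of Definition \ref{W} for $N$ and the image of $B$. They inherit principal $\pi_1(N)$--coverings from $\R\times\Mt$, and these have simply connected components because $D$ is a ball. By Lemma \ref{lift} we obtain a map of unital differential algebras
\[
\Psi=\Phi_{W'}\circ\Phi_W\colon\ \CCt(N)\longrightarrow\CCt(N\sqcup S)\longrightarrow\CCt(N).
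\]
The glued cobordism is a deformation of the symplectisation. Hence, by Lemmas \ref{lift} and \ref{trivial}, $\Psi$ is chain homotopic to an isomorphism. In particular it is injective in homology.

Let $\gamma\in F$ be good, and consider a building which contributes to $\Phi_W(\gamma)$. Its levels in $\R\times N$ above $W$ end at the images of descendants of $\gamma$, and these descendants belong to $F$. By Proposition \ref{confined}, all its components in $W$ have their negative ends in $S$. So its lower levels lie in $\R\times S$, and $\Phi_W(\gamma)$ is a polynomial in the orbits of the lifts of $S$. The component of $W'$ with positive end $S$ is $\C^2$, which has no negative end. So $\Phi_{W'}$ sends these orbits to constants, and we conclude that
\[
\Psi(\gamma)\in\Q\quad\text{for every good orbit }\gamma\in F .
\]
By Proposition \ref{base}, the map $\Psi\circ\Xi$ is injective in homology, and it sends every polynomial in the good orbits of $F$ to a constant.

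Let $z\in\CCt(M)$ be a cycle, and choose $F$ so that $z$ is such a polynomial. Then $\Psi\Xi(z)$ is a constant $c$, so $\Psi\Xi(z-c)=0$, and $z-c$ is a boundary. Thus the unit is surjective in homology. If we had $1=dw$, we could choose $F$ for $w$ and obtain $1=d\,\Psi\Xi(w)=0$. Thus the unit is injective as well.
\end{proof}

It remains to divide by the deck group. For an algebra $A$ with an action of $\pi$, we denote by $A_\pi$ its quotient by the ideal generated by the elements $a-ga$. The next proof is an equivariant version of the standard lifting argument for Sullivan algebras \cite{Su}.

\begin{lemma}\label{descent}
Let $A$ be a $\Z/2$--graded differential $\Q$--algebra which is free graded commutative on a set of generators. Let $\pi$ act by automorphisms of $A$ which permute the generators freely. Suppose that the generators have a $\pi$--invariant action, with values in a well ordered set, and that the differential of each generator is a polynomial in generators of smaller action. If the unit $\Q\to A$ induces an isomorphism in homology, then so does the unit $\Q\to A_\pi$.
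\end{lemma}

\begin{proof}
For a graded vector space $V$, let $P(V)$ be the free graded commutative algebra on symbols $\langle v\rangle$ and $\delta\langle v\rangle$, linear in $v\in V$, with the differential $\delta$ indicated by the notation. Since we work over $\Q$, its homology is $\Q$ by the Poincar\'e lemma.

Take for $V$ the vector space underlying $A$. The formulas $\langle a\rangle\mapsto a$ and $\delta\langle a\rangle\mapsto da$ define an equivariant surjection of differential algebras $p\colon P(V)\to A$. By hypothesis $p$ is an isomorphism in homology, so $\ker p$ is acyclic.

We construct an equivariant map of differential algebras $\sigma\colon A\to P(V)$ with $p\sigma=\mathrm{id}$, by induction on the action. Suppose that $\sigma$ is defined on the generators of action smaller than that of $x$. Then $\sigma(dx)-\delta\langle x\rangle$ is a cycle in $\ker p$, so it equals $\delta k$ for some $k\in\ker p$ with the parity of $x$. We put $\sigma(x)=\langle x\rangle+k$, which gives $\delta\sigma(x)=\sigma(dx)$ and $p\sigma(x)=x$. We make this choice for one generator $x$ in each $\pi$--orbit, and put $\sigma(gx)=g\sigma(x)$. This is well defined because the generators are permuted freely.

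Passing to the quotients we obtain unital maps $A_\pi\to P(V)_\pi\to A_\pi$ whose composition is the identity. Now $P(V)_\pi=P(V')$, where $V'$ is the space of coinvariants of $V$, and its homology is $\Q$. Hence the homology of $A_\pi$ is a unital retract of $\Q$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{aspherical}]
The actions of the closed orbits form a closed discrete subset of $(0,\infty)$. By Proposition \ref{upstairs} we can apply Lemma \ref{descent} to $A=\CCt(M)$, and by Lemma \ref{lift} we have $A_\pi=CC^{\contr}(M)$.
\end{proof}

Theorem \ref{aspherical} has a direct consequence for the Reeb flows.

\begin{cor}
Let $(M,\xi)$ be closed, aspherical and universally tight. If a nondegenerate Reeb flow for $\xi$ has a contractible orbit, then it has at least two simple contractible orbits. One of them is positive hyperbolic, and another is elliptic or negative hyperbolic.
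\end{cor}

\begin{proof}
Since $\pi$ is torsion free, the simple orbit underlying a contractible orbit is contractible. Simple orbits are good, so $CC^{\contr}(M)$ has a generator. The odd generators are exactly the covers of the positive hyperbolic simple orbits, so we must show that both parities occur.

If all generators were even, the differential would vanish and the homology would not be $\Q$. Suppose that all generators are odd. A generator of least action is a cycle, because $1$ is not a boundary. The same holds for a generator $\gamma$ if $d\gamma$ is constant. In general $d\gamma$ has no constant term: the map to $P(V')$ constructed in Lemma \ref{descent}, followed by the evaluation of all symbols at zero, is an augmentation, and it vanishes on odd elements. Since $d\gamma$ is even, $d$ therefore increases the length of the monomials. So a generator of least action is an odd cycle which is not a boundary, contradicting Theorem \ref{aspherical}.
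\end{proof}

\section{The remaining manifolds}

For manifolds with finite fundamental group we use the known classification results, after excluding one orientation by a homotopy argument.

\begin{lemma}\label{spherical}
A universally tight contact structure on a closed $3$--manifold with finite fundamental group is Stein fillable.
\end{lemma}

\begin{proof}
By geometrisation the manifold is $M=S^3/G$, where $G$ is a finite subgroup of $U(2)$ acting freely. If $G$ is abelian then $M$ is $S^3$ or a lens space, and all its tight contact structures are Stein fillable \cite{E1,Gi,H}. So we assume that $G$ is not abelian, and we orient $M$ as the link of the singularity $\C^2/G$.

Fix a trivialisation of $TM$ and lift it to $S^3$. A cooriented plane field on $M$ is then a map $M\to S^2$. Let $K$ and $K'$ be the preimages of two regular values. The Hopf invariant of the lifted plane field is $|G|\operatorname{lk}_M(K,K')$. The linking number lies in $|H_1(M)|^{-1}\Z$, so the Hopf invariant is divisible by the order of the commutator subgroup of $G$, which is at least two.

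The standard positive contact structure on $S^3$ is $G$--invariant. The Hopf invariant of the standard negative contact structure differs from that of the positive one by $\pm1$. Hence the negative one is not homotopic to the lift of a cooriented plane field on $M$. By the uniqueness of the tight contact structure on $S^3$ \cite{E1}, a universally tight contact structure on $M$ must induce the orientation of the link.

With this orientation $M$ is a Seifert manifold over $S^2$ with three singular fibres and integral Euler number $e_0\le-2$. It is an $L$--space by \cite{OS2}. On such a manifold every positive tight contact structure is Stein fillable. This is due to Wu \cite{Wu} for $e_0\le-3$, and to Ghiggini \cite{G2} for the $L$--spaces with $e_0=-2$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
By Colin \cite{Co}, $(M,\xi)$ is a contact connected sum of prime tight contact manifolds $(M_i,\xi_i)$. We check that these are universally tight. The complement of some Darboux balls in $M_i$ embeds in $M$, injectively on fundamental groups. So the universal cover of $M_i$ is tight in the complement of a locally finite family of disjoint Darboux balls. An overtwisted disc would meet only finitely many of these balls, and could be moved off them by a contact isotopy. Hence there is none.

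If $M_i$ is aspherical, Theorem \ref{aspherical} gives a unital homomorphism
\[
CH(M_i,\xi_i)\to CH^{\contr}(M_i,\xi_i)=\Q .
\]
Otherwise $M_i$ is $S^1\times S^2$ or has finite fundamental group. In these cases $\xi_i$ is Stein fillable, by \cite{E1} and by Lemma \ref{spherical} respectively, and the filling gives a unital homomorphism $CH(M_i,\xi_i)\to\Q$.

Finally, Weinstein $1$--handles form an exact cobordism with positive end $M$ and negative end $\bigsqcup_iM_i$. It induces a unital homomorphism $CH(M,\xi)\to\bigotimes_iCH(M_i,\xi_i)$, which we compose with the previous ones.
\end{proof}

\section{Final considerations}

In the proof of Theorem \ref{aspherical} the dimension was used only to know that $\pi_1(M)$ is residually finite and that $\Mt$ is standard. The same proof therefore shows that $CH^{\contr}(M,\xi)\cong\Q$ for a closed contact manifold of any dimension, if its fundamental group is residually finite and its universal cover is contactomorphic to the standard $\R^{2n+1}$.

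Theorem \ref{aspherical} says that the contractible Reeb orbits of a universally tight contact structure on an aspherical $3$--manifold cancel algebraically. Our argument does not show that they can be cancelled geometrically. The theorem does show that contact homology gives no obstruction to doing so, which supports the following statement, suggested by the constructions of \cite{CH,Z}.

\begin{conj}
Every universally tight contact structure on a closed aspherical $3$--manifold is hypertight.
\end{conj}

The hypothesis of Theorem \ref{main} cannot be weakened to tightness, by \cite{A}. It is also not necessary for the conclusion, since there are Stein fillable contact structures which are virtually overtwisted. It would be interesting to find a topological condition which is equivalent to the nonvanishing of the contact homology of $M$ itself, without passing to covers.

\end{document}
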